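\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title[Invariable generation of lattices]{Invariable generation of lattices and the congruence subgroup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is \emph{invariably generated} if no proper subgroup meets all of its conjugacy classes. Kantor, Lubotzky and Shalev asked whether, for arithmetic groups, this goes together with the congruence subgroup property. We show that it does not: for $n\ge 3$ the groups $\SL_n(\Z[i])$ and $\SL_n(\F_q[t])$ are not invariably generated. The same is true of every lattice in $\SL_n(\C)$, $\SL_n(\HH)$, $\SU(p,q)$, $\Sp(p,q)$, $\SO^*(2n)$ or $\SL_n(\F_q((t)))$, and of every torsion-free cocompact lattice in a complex simple Lie group.
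\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma$ is called \emph{invariably generated}, or IG, if one obtains a generating set whenever one picks an element from each conjugacy class. Equivalently, no proper subgroup meets every conjugacy class. The name is due to Dixon \cite{Dixon}. The property goes back to Wiegold \cite{W76}, who proved that virtually solvable groups have it and that non-abelian free groups do not.

Kantor, Lubotzky and Shalev \cite{KLS} studied invariable generation of linear groups. Recall that an arithmetic group has the \emph{congruence subgroup property} (CSP) if its congruence kernel is finite. They proved that the profinite completion of such a group is invariably generated, in the topological sense, by a finite set. They asked whether IG and CSP are correlated among arithmetic groups. Serre's conjecture predicts CSP exactly in higher rank, and Gelander \cite{Gel} showed that lattices in rank one Lie groups are not IG. The remaining issue is whether CSP implies IG.

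A negative answer was published by Gelander and Meiri \cite{GM1}, and is quoted in later work such as \cite{GGJ}. However, in the revised version \cite{GM2} the authors report a gap, which they could not repair, in the proof of their theorem on integral orthogonal groups of signature $(2,2)$. The results of \cite{GM2} concern \emph{regular} lattices, in which every non-trivial element is a regular unipotent or has eigenvalues of pairwise distinct absolute values. The examples given there are cocompact lattices in $\SL_3(\R)$ defined by division algebras. Their CSP is recorded there as unknown, so the resulting answer is conditional on Serre's conjecture.

We give an unconditional answer. It comes from the following theorem, in which nothing is assumed about the elements of the lattice.

\begin{theorem}\label{main}
Let $G$ be one of the following groups:
\begin{enumerate}
\item $\SL_n(\C)$ or $\SL_n(\HH)$, where $n\ge2$;
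\item $\SU(p,q)$ or $\Sp(p,q)$, where $p,q\ge1$, or $\SO^*(2n)$, where $n\ge3$;
\item $\SL_n(k)$, where $n\ge 2$ and $k$ is a local field of positive characteristic.
\end{enumerate}
Then no lattice $\Gamma$ in $G$ is invariably generated. In fact $\Gamma$ has a subgroup of infinite index which meets every conjugacy class and which, modulo the center of $G$, is a free product of cyclic groups.
\end{theorem}

For $n\ge3$, Bass, Milnor and Serre \cite{BMS} proved that the congruence kernel of $\SL_n(\F_q[t])$ is trivial, and that the congruence kernel of $\SL_n(\mathcal O)$ is finite when $\mathcal O$ is the ring of integers of an imaginary quadratic field. These groups are lattices in $\SL_n(\F_q((1/t)))$ and in $\SL_n(\C)$, respectively. Hence:

\begin{corollary}
The congruence subgroup property does not imply invariable generation. For $n\ge3$, the groups $\SL_n(\Z[i])$ and $\SL_n(\F_q[t])$ have CSP, and neither they nor their subgroups of finite index are invariably generated.
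\end{corollary}

Theorem \ref{main} also gives examples in characteristic zero whose congruence kernel is trivial. By \cite{Rag,PR}, the groups $\SU(p,q)\cap\SL_{p+q}(\Z[i])$ with $p,q\ge2$ are of this kind. For cocompact lattices we can treat further Lie groups.

\begin{theorem}\label{cocompact}
Let $G$ be a connected Lie group with finite center which is locally isomorphic to a complex simple Lie group, to $\SO(p,2)$ with $p\ge4$, or to one of $E_{6(-14)}$, $E_{6(-26)}$, $E_{7(-25)}$. Then every torsion-free cocompact lattice in $G$ has a free subgroup of infinite index which meets every conjugacy class.
\end{theorem}

We follow the argument by which Gelander, Golan and Juschenko \cite{GGJ} showed that Thompson's groups $T$ and $V$ are not IG, and which has precursors in \cite{W76,Gel}. One finds an open wandering set for each element separately, enlarges it by conjugation, and plays ping-pong with one element from each conjugacy class. The use of projective ping-pong \cite{Tits} and of Poincar\'e recurrence for this purpose is taken from \cite{GM2}. What is new is the construction of wandering sets for elements that are not regular. Such an element may have several eigenvalues of maximal modulus, and its powers then rotate as they grow. Over $\C$ and $\HH$ we choose a flag which sees only one of these eigenvalues. In positive characteristic we show that the rotations form a set of dimension zero. The method does not apply to $\SL_n(\Z)$, $n\ge 3$; see Remark \ref{real}.

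\section{Flags and lattices}

\subsection{Flag spaces}

Let $D$ be $\R$, $\C$, $\HH$ or a local field of positive characteristic. Let $V=D^n$ be a right vector space, with the Euclidean norm in the first three cases and the maximum norm in the last. Linear maps carry the operator norm, and $\PP(V)$ is the space of lines $xD$. By a \emph{scalar} we mean an element of the center of $D$, or the map that it defines. Every non-zero linear map has a scalar multiple of norm $1$.

A \emph{flag} $\xi$ is a line in $V$ together with a hyperplane containing it. We choose a unit vector $v_\xi$ spanning the line and a linear form $f_\xi$ of norm $1$ defining the hyperplane, so that $f_\xi(v_\xi)=0$. For a linear map $E$, the number $|f_\xi(Ev_\eta)|$ does not depend on these choices. As $E$ ranges over the maps of norm $1$, these functions of $(\xi,\eta)$ are equicontinuous.

Flags $\xi,\eta$ are \emph{transverse} if $f_\xi(v_\eta)\neq0$ and $f_\eta(v_\xi)\neq0$. This is an open condition. For linear maps $g_j$, we write $g_j\to(\eta,\xi)$ if suitable scalar multiples of the $g_j$ converge to a map with image $v_\eta D$ and kernel $\ker f_\xi$.

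\begin{definition}
Let $G$ be a second countable locally compact group with a continuous linear action on $V$. A $G$-orbit $X$ of flags is a \emph{flag space} for $G$ if the following hold.
\begin{enumerate}
\item[(F1)] For every $\xi\in X$, the flags transverse to $\xi$ are dense in $X$.
\item[(F2)] For every $\gamma\in G$, the set $\{\xi\in X: f_\xi(\gamma v_\xi)\neq0\}$ is empty or dense.
\item[(F3)] For all transverse $\eta,\xi\in X$ there is $b\in G$ with $b^j\to(\eta,\xi)$ and $b^{-j}\to(\xi,\eta)$ as $j\to+\infty$.
\end{enumerate}
\end{definition}

\begin{remark}\label{analytic}
Suppose that $G$ is a connected Lie group, or $\SL_n(k)$ acting on $k^n$, and that the orbit $X$ contains a transverse pair. Then (F1) and (F2) hold. Indeed, the functions $f_\xi(gv_\eta)$, $f_\eta(g^{-1}v_\xi)$ and $f_\xi(g^{-1}\gamma gv_\xi)$ of $g\in G$ are analytic in the first case and polynomial in the second. So each of them is either identically zero or non-zero on a dense open set.
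\end{remark}

\subsection{The classical groups}\label{classical}

The groups in Theorem \ref{main} are of two kinds. In the \emph{linear case}, $G=\SL_n(D)$ and we let $X$ be the set of all flags.

In the \emph{unitary case}, $D$ is $\C$ or $\HH$ and $G$ preserves a non-degenerate form $h$ with
$$h(xa,yb)=\bar a\,h(x,y)\,b,\qquad h(y,x)=\varepsilon\,\overline{h(x,y)}.$$
Here $\varepsilon=-1$ for $\SO^*(2n)$ and $\varepsilon=1$ otherwise. We let $X$ be the set of flags $(vD,v^\perp)$ with $v\ne0$ isotropic. It is a single orbit by Witt's theorem. In both cases the center of $G$ is the finite group of scalars in $G$.

We will twice use the following fact. If $D$ is $\C$ or $\HH$ and $c\in D$, then
\begin{equation}\label{anti}
cz=\bar zc\ \text{ for all }z\in D\quad\Longrightarrow\quad c=0.
\end{equation}
For $\C$, take $z=i$. For $\HH$, an element which anticommutes with $i$ and $j$ commutes with $ij$, so it can anticommute with $ij$ only if it is zero.

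\begin{lemma}\label{classicalflags}
In both cases $X$ is a flag space for $G$, and for every non-scalar $\gamma\in G$ there is $\xi\in X$ with $f_\xi(\gamma v_\xi)\ne0$.
\end{lemma}

\begin{proof}
Remark \ref{analytic} gives (F1) and (F2). If $\eta,\xi$ are transverse, then $V=v_\eta D\oplus v_\xi D\oplus(\ker f_\eta\cap\ker f_\xi)$. Fix a scalar $z$ with $|z|>1$, real if $D$ is $\C$ or $\HH$. The map $b$ which acts on the three summands by $z$, $z^{-1}$ and $1$ lies in $G$ and satisfies (F3).

In the linear case, a non-scalar $\gamma$ moves some line $vD$. We then choose $f$ with $f(v)=0$ and $f(\gamma v)\neq0$.

In the unitary case, suppose that $h(x,\gamma x)=0$ for all isotropic $x$. Let $v\neq 0$ be isotropic, and choose an isotropic $w$ with $h(v,w)=1$. For $u\in\{v,w\}^\perp$ and $t\in\R$, the vector $x=v+ut-w\,h(u,u)t^2/2$ is isotropic. The coefficient of $t$ in $h(x,\gamma x)$ gives
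$$h(u,\gamma v)+h(v,\gamma u)=0.$$
Replacing $u$ by $uz$, we see that $c=h(u,\gamma v)$ satisfies $cz=\bar zc$ for all $z\in D$. So $c=0$ by \eqref{anti}. Hence $\gamma v\in vD+wD$, and $h(v,\gamma v)=0$ forces $\gamma v\in vD$. Thus $\gamma$ acts trivially on $X$. The kernel of this action is a proper closed normal subgroup of the connected simple Lie group $G$, so $\gamma$ is central.
\end{proof}

\subsection{Contracting sequences in a lattice}

The next lemma is the recurrence argument of \cite{GM2}.

\begin{lemma}\label{recurrence}
Let $X$ be a flag space for $G$, and let $\Gamma$ be a lattice in $G$. For all transverse $\eta,\xi\in X$ there are $\delta_j\in\Gamma$ with $\delta_j\to(\eta,\xi)$ and $\delta_j^{-1}\to(\xi,\eta)$.
\end{lemma}

\begin{proof}
Let $b$ be as in (F3), and let $\Omega_j$ be a decreasing basis of identity neighborhoods in $G$. The image of $\Omega_j$ in $G/\Gamma$ has positive measure. By Poincar\'e recurrence there are $m_j\ge j$ and $\omega_j,\omega_j'\in\Omega_j$ with $\delta_j=\omega_j^{-1}b^{m_j}\omega_j'\in\Gamma$. Since $\omega_j$ and $\omega_j'$ tend to the identity, these elements are as required.
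\end{proof}

\section{Wandering sets and ping-pong}

In this section $X$ is a flag space for $G$, and $\Gamma$ is a lattice in $G$. We need a quantitative form of the wandering sets of \cite{GGJ}.

\begin{definition}
Let $\gamma\in G$. A non-empty open set $O\subseteq X$ is \emph{uniformly $\gamma$-wandering} if there is $c>0$ such that
$$|f_\xi(\gamma^mv_\eta)|\ge c\,\|\gamma^m\|$$
for all $\xi,\eta\in O$ and all $m\in\Z$ for which $\gamma^m$ is not scalar.
\end{definition}

Since $f_\xi(v_\xi)=0$, the inequality implies $\gamma^mO\cap O=\emptyset$. Let us say that a flag $\xi$ \emph{detects} $\gamma$ if
$$\liminf_{m\to+\infty}\frac{|f_\xi(\gamma^mv_\xi)|}{\|\gamma^m\|}>0.$$

\begin{lemma}\label{criterion}
An element $\gamma\in G$ has a uniformly wandering set if both of the following hold.
\begin{enumerate}
\item For each non-scalar power $\gamma^m$ there is $\xi\in X$ with $f_\xi(\gamma^mv_\xi)\ne0$.
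\item Either $\gamma$ has finite order, or some flag in $X$ detects both $\gamma$ and $\gamma^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (2) and equicontinuity, there are $c>0$ and a non-empty open set $O_1\subseteq X$ on which $|f_\xi(\gamma^mv_\xi)|\ge c\|\gamma^m\|$ for all but a fixed finite set of powers of $\gamma$. By (1) and (F2), there is $\xi\in O_1$ with $f_\xi(\gamma^mv_\xi)\neq0$ for each non-scalar power in this finite set. By equicontinuity, a small neighborhood of $\xi$ is uniformly $\gamma$-wandering.
\end{proof}

\begin{lemma}\label{conjugate}
Suppose that $\gamma\in\Gamma$ has a uniformly wandering set. Let $\eta\in X$. Let $A\subseteq\PP(V)$ be a compact set of lines, none contained in $\ker f_\eta$, and let $U$ be a neighborhood of the line $v_\eta D$. Then there is $\delta\in\Gamma$ such that $\delta\gamma^m\delta^{-1}A\subseteq U$ whenever $\gamma^m$ is not scalar.
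\end{lemma}

\begin{proof}
By (F1), the wandering set contains a flag $\xi$ transverse to $\eta$. Take $\delta_j$ as in Lemma \ref{recurrence}. There are scalar multiples $R_j$ of $\delta_j$ and $R_j'$ of $\delta_j^{-1}$, and non-zero $a,a'\in D$, such that
$$R_jx\to v_\eta\,a\,f_\xi(x),\qquad R_j'x\to v_\xi\,a'f_\eta(x)$$
uniformly on unit vectors. Let $E$ be a scalar multiple of norm $1$ of a non-scalar power of $\gamma$, and let $x$ be a unit vector with $xD\in A$. Then
$$R_jER_j'x=v_\eta\cdot a\,f_\xi(Ev_\xi)\,a'f_\eta(x)+o(1),$$
uniformly in $E$ and $x$. The coefficient of $v_\eta$ is bounded away from zero, again uniformly. So $\delta=\delta_j$ works for large $j$.
\end{proof}

\begin{theorem}\label{pingpong}
Suppose that every element of $\Gamma$ has a uniformly wandering set. Then $\Gamma$ has a subgroup of infinite index which meets every conjugacy class and which, modulo scalars, is a free product of cyclic groups.
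\end{theorem}

\begin{proof}
Fix $\eta_\infty\in X$. By (F1) we can choose, inductively, flags $\eta_0,\eta_1,\dots$ converging to $\eta_\infty$ and transverse to each other and to $\eta_\infty$. Write $v_i=v_{\eta_i}$ and $f_i=f_{\eta_i}$. Then
$$c_i=\inf_{j\ne i}\min\{|f_i(v_j)|,|f_j(v_i)|\}$$
lies in $(0,1]$. Put
$$U_i=\{xD:\|x-v_i\|<c_i/4\},\qquad A_i=\{xD:|f_i(x)|\ge c_i\|x\|/2\}.$$
If $\|x-v_i\|<c_i/4$, then $|f_i(x)|<c_i\|x\|/3$. If $j\neq i$ and $\|x-v_j\|<c_j/4$, then $|f_i(x)|\ge\frac34|f_i(v_j)|\ge\frac35c_i\|x\|$. Hence
\begin{equation}\label{table}
U_i\cap A_i=\emptyset,\qquad U_j\subseteq A_i\quad(j\ne i).
\end{equation}

The group $\Gamma$ is countable, and it has non-scalar elements by Lemma \ref{recurrence}. Let $C_1,C_2,\dots$ be a sequence of non-scalar conjugacy classes of $\Gamma$ in which each such class occurs with some index $i\ge2$. By Lemma \ref{conjugate} there is $\gamma_i\in C_i$ all of whose non-scalar powers map $A_i$ into $U_i$.

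Consider a product $\gamma_{i_1}^{m_1}\cdots\gamma_{i_r}^{m_r}$ of non-scalar factors, where $r\ge1$ and consecutive indices are distinct. By \eqref{table} it maps $U_0$ into $U_{i_1}$, which is disjoint from $U_0$. So the product is not scalar. Therefore, modulo scalars, the $\gamma_i$ generate the free product of the cyclic groups $\langle\gamma_i\rangle$.

Let $H$ be generated by the $\gamma_i$ with $i\ge2$ and by the scalars in $\Gamma$. Then $H$ meets every conjugacy class. Modulo scalars it is a non-trivial proper free factor of $\langle H,\gamma_1\rangle$, so its index is infinite.
\end{proof}

\section{Lattices in the classical groups are not invariably generated}

Let $G$ and $X$ be as in Section \ref{classical}. Call $\gamma\in G$ \emph{unbounded} if $\{\gamma^m:m\in\Z\}$ is unbounded. In view of Lemmas \ref{classicalflags} and \ref{criterion}, our task is to find a flag which detects a given unbounded element and its inverse.

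\subsection{Complex and quaternionic groups}

Let $D$ be $\C$ or $\HH$, and regard $V$ as a right vector space over $\C\subseteq D$. Write the Jordan decomposition of $\gamma\in G$ as $\gamma=s\,e^N$, with $s$ semisimple, $N$ nilpotent and $sN=Ns$. Both $s$ and $N$ are $D$-linear. In the unitary case, $s$ preserves $h$ and $N$ is skew-adjoint. We have
$$V=\bigoplus_{\lambda\in\C}V_\lambda,\qquad V_\lambda=\{w: sw=w\lambda\}.$$
For $r>0$ let $V^r$ be the sum of the $V_\lambda$ with $|\lambda|=r$. It is a $D$-subspace, since $V_\lambda j=V_{\bar\lambda}$ when $D=\HH$.

Let $\rho$ be the largest $r$ with $V^r\ne0$, and let $d$ be the largest integer with $N^dV^\rho\neq0$. Then $\|\gamma^m\|=O(\rho^mm^d)$ as $m\to+\infty$. The complex determinant of $\gamma$ is $1$. So if $\gamma$ is unbounded, there are two possibilities. Either $\gamma$ and $\gamma^{-1}$ both have spectral radius greater than $1$, or $V=V^1$ and $d\ge1$.

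Call $w$ a \emph{leading vector} of $\gamma$ if $w\in V_\lambda$ for a single $\lambda$ with $|\lambda|=\rho$, and $N^dw\neq0$. Leading vectors exist, and they satisfy
$$\gamma^mw=\frac{m^d}{d!}\,\bigl(N^dw+o(1)\bigr)\,\lambda^m .$$
This has the following consequence.

\begin{remark}\label{leading}
Let $v=w+w'$, where $w$ is a leading vector of $\gamma$ and $\|\gamma^mw'\|=o(\rho^mm^d)$ as $m\to+\infty$. If $f(v)=0$ and $f(N^dw)\ne0$, then the flag $(vD,\ker f)$ detects $\gamma$.
\end{remark}

\begin{lemma}\label{linear}
Let $\gamma\in\SL_n(D)$ be unbounded, where $D$ is $\C$ or $\HH$. Then some flag detects both $\gamma$ and $\gamma^{-1}$.
\end{lemma}

\begin{proof}
Suppose that $\rho>1$. Let $w$ and $w'$ be leading vectors of $\gamma$ and $\gamma^{-1}$, and let $d'$ be the exponent $d$ of $\gamma^{-1}$. Then $w'\in V^r$ for some $r<1$, so $\gamma^mw'\to0$ and $\gamma^{-m}w\to0$. Put $v=w+w'$. Neither $N^dw\in V^\rho$ nor $N^{d'}w'\in V^r$ lies in $vD$. Hence there is a linear form $f$ which vanishes at $v$ and at neither of these two vectors. Apply Remark \ref{leading} to $\gamma$ and to $\gamma^{-1}$.

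Suppose that $\rho=1$. A leading vector $w$ of $\gamma$ is also one of $\gamma^{-1}$. As $N$ is nilpotent and $d\ge1$, we have $N^dw\notin wD$. Take $v=w$, and choose $f$ with $f(w)=0$ and $f(N^dw)\ne0$.
\end{proof}

\begin{lemma}\label{unitary}
In the unitary case, let $\gamma\in G$ be unbounded. Then some flag in $X$ detects both $\gamma$ and $\gamma^{-1}$.
\end{lemma}

\begin{proof}
We have $|h(v,\gamma^{-m}v)|=|h(v,\gamma^mv)|$. Also, $\gamma^{-m}$ is the $h$-adjoint of $\gamma^m$, so their norms are comparable. It therefore suffices to detect $\gamma$. For $x\in V_\lambda$ and $y\in V_{\lambda'}$, the invariance of $h$ under $s$ gives
\begin{equation}\label{orth}
h(x,y)=\bar\lambda\,h(x,y)\,\lambda'.
\end{equation}

Suppose that $\rho>1$. By \eqref{orth}, the spaces $V^\rho$ and $V^{1/\rho}$ are totally isotropic and dual to each other. Let $w$ be a leading vector, and choose $w'\in V^{1/\rho}$ with $h(w',N^dw)\ne0$. After multiplying $w'$ by a non-zero element of $D$, we may assume that $h(w',w)$ is purely imaginary if $\varepsilon=1$ and real if $\varepsilon=-1$. Then $v=w+w'$ is isotropic, and $h(v,N^dw)=h(w',N^dw)\ne0$. Remark \ref{leading} applies with $f=h(v,\cdot)$.

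Suppose that $\rho=1$, so that $d\ge1$ and $N^{d+1}=0$. Choose $\lambda$ with $N^dV_\lambda\neq0$. By \eqref{orth}, $V_\lambda$ is orthogonal to $V_{\lambda'}$ unless $\lambda'$ is conjugate to $\lambda$ in $D$. So $h$ is non-degenerate on the $D$-span of $V_\lambda$, and the form $\phi(x,y)=h(x,N^dy)$ is non-zero on $V_\lambda$.

Let $D'$ be the centralizer of $\lambda$ in $D$, which is $\C$ or $\HH$. Then $V_\lambda$ is a $D'$-space, and by \eqref{orth} the form $\phi$ takes its values on $V_\lambda$ in $D'$. Assume that $\phi(x,x)=0$ for all $x\in V_\lambda$. Then $\phi(x,y)=-\phi(y,x)$, and so for $z\in D'$
$$\phi(x,y)z=\phi(x,yz)=-\phi(yz,x)=\bar z\,\phi(x,y).$$
By \eqref{anti} this gives $\phi=0$, a contradiction. Hence there is $w\in V_\lambda$ with $h(w,u)\ne0$, where $u=N^dw$.

The vector $u$ is isotropic, since $h(u,u)=\pm h(w,N^{2d}w)=0$. Choose $a\in D$ with $h(w,u)a=-h(w,w)/2$. Then $v=w+ua$ is isotropic, and $h(v,u)=h(w,u)\ne0$. The vectors $\gamma^m(ua)=s^m(ua)$ are bounded, so Remark \ref{leading} applies again.
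\end{proof}

\begin{remark}\label{real}
Lemma \ref{linear} is false over $\R$. Let $\gamma\in\SL_3(\R)$ have eigenvalues $\rho e^{\pm i\alpha}$, with $\rho>1$ and $\alpha/\pi$ irrational. For real $v$ and $f$ we have $\rho^{-m}f(\gamma^mv)=\mathrm{Re}(ce^{im\alpha})+o(1)$ for some $c\in\C$. So no real flag detects $\gamma$.
\end{remark}

\subsection{Positive characteristic}

Let $k$ be a local field of characteristic $p>0$, with ring of integers $\mathcal O$ and uniformizer $\varpi$. We normalize the absolute value so that multiplication by $z$ scales Haar measure on $k$ by $|z|$. Here the eigenvectors of an element need not be defined over $k$, so a different argument is needed.

\begin{lemma}\label{charp}
Let $\gamma\in\SL_n(k)$ be unbounded. Then some flag detects both $\gamma$ and $\gamma^{-1}$.
\end{lemma}

\begin{proof}
If all eigenvalues of a matrix $g$ have absolute value $1$, then $\mathcal O[g]$ is a compact ring containing $g^{-1}$, so $\langle g\rangle$ is bounded. Hence the largest absolute value $\rho$ of an eigenvalue of $\gamma$ exceeds $1$, and the smallest is less than $1$. The roots of an irreducible polynomial over $k$ all have the same absolute value. So there is a $\gamma$-invariant decomposition $V=V_+\oplus V_0\oplus V_-$ over $k$, where $V_+$ and $V_-$ correspond to these two extreme values.

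Choose $a\ge1$ and $z\in k$ with $|z|=\rho^a$, and let $g$ be the restriction of $z^{-1}\gamma^a$ to $V_+$. The group $\langle g\rangle$ is bounded, so it preserves an $\mathcal O$-lattice in $V_+$. After replacing $a$ by a multiple and $z$ by the corresponding power, we may assume that $g\equiv1\bmod\varpi$ on this lattice. Then
$$g^{p^j}-1=(g-1)^{p^j}\equiv0\bmod\varpi^{p^j}\qquad(j\ge 0).$$
Fix $0\ne w\in V_+$, and let $Q_+$ be the closure of $\{\gamma^ig^lw:0\le i<a,\ l\ge0\}$. It is a compact subset of $V_+\setminus\{0\}$, and it is covered by $O(p^j)$ balls of radius $O(|\varpi|^{p^j})$ with centers in $Q_+$. Fix $0\ne w'\in V_-$, and define $Q_-\subseteq V_-\setminus\{0\}$ in the same way from $\gamma^{-1}$ and $w'$.

Put $v=w+w'$ and $Q=Q_+\cup Q_-$. Let $\nu$ be the Haar probability measure on the group of linear forms $f$ with $f(v)=0$ and $\|f\|\le1$. The compact set $Q$ is disjoint from the line $vk$. Hence there is a constant $C$ such that
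$$\nu\{f:|f(y)|\le r\}\le Cr\qquad(y\in Q,\ r>0).$$
A form which vanishes at a point of a ball of radius $r$ has absolute value at most $r$ at its center. So the forms that vanish somewhere on $Q$ have measure $O(p^j|\varpi|^{p^j})$ for every $j$, and thus measure zero. Choose $f$ with $f(v)=0$ and with no zero on $Q$.

For $m=al+i\to+\infty$, where $0\le i<a$, we have $\|\gamma^m\|=O(|z|^l)$ and
$$z^{-l}f(\gamma^mv)=f(\gamma^ig^lw)+o(1).$$
Since $|f|$ is bounded below on $Q_+$, the flag $(vk,\ker f)$ detects $\gamma$. In the same way it detects $\gamma^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma\in\Gamma$. Since $\Gamma$ is discrete, $\gamma$ has finite order or is unbounded. The first condition of Lemma \ref{criterion} holds by Lemma \ref{classicalflags}. The second holds by Lemmas \ref{linear}, \ref{unitary} and \ref{charp}. So $\gamma$ has a uniformly wandering set, and Theorem \ref{pingpong} applies.
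\end{proof}

\section{Cocompact lattices in further simple groups are not invariably generated}

We now adapt the argument to the groups of Theorem \ref{cocompact}. A torsion-free lattice injects into the adjoint group, so we assume that $G$ has trivial center. We regard $G$ as a real Lie group, acting on its Lie algebra $\g$ with Killing form $\kappa$. For the structure theory used below see \cite{Hel}, and for Bruhat cells see \cite{DKV}.

Fix an Iwasawa decomposition $G=KAN$, with restricted root spaces $\g_\alpha$, Weyl group $\mathcal W$ and highest root $\theta$. The \emph{multiplicity} of $\alpha$ is $\dim\g_\alpha$. By the tables in \cite[Chapter X]{Hel}, one of the following holds.
\begin{enumerate}
\item[(a)] All multiplicities are even. This covers the complex groups and $E_{6(-26)}$.
\item[(b)] The root system is of type $C_r$ or $BC_r$, and the roots $\pm e_i\pm e_j$ with $i\neq j$ have even multiplicity $\mu$. This covers $E_{6(-14)}$ and $E_{7(-25)}$, with $\mu=6$ and $\mu=8$.
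\item[(c)] The root system is of type $C_2$, and the roots $\pm e_1\pm e_2$ have multiplicity $\mu\ge2$. This covers $\SO(p,2)$, with $\mu=p-2$.
\end{enumerate}

\subsection{The flag space}

Let $d=\dim\g_\theta$ and $V=\bigwedge^d\g$, with the invariant non-degenerate symmetric form $B$ induced by $\kappa$. Let $X$ be the $G$-orbit of the subspace $\g_\theta$. It is compact, since $AN$ stabilizes $\g_\theta$. We identify a subspace $\xi\in X$ with the flag in $V$ formed by the line $\bigwedge^d\xi$ and its $B$-orthogonal hyperplane. Thus $\xi$ and $\eta$ are transverse exactly when $\kappa$ pairs them non-degenerately.

By the Bruhat decomposition, $X$ is the disjoint union of the cells $N\g_\beta$, where $\beta\in\mathcal W\theta$. The cell $N\g_\beta$ is a Euclidean space of dimension
\begin{equation}\label{cell}
\sum_{\alpha>0,\ (\alpha,\beta)<0}\dim\g_\alpha .
\end{equation}
In particular, every pair in $X\times X$ is conjugate to a pair $(\g_\beta,\g_\theta)$. Hence every transverse pair is conjugate to $(\g_\theta,\g_{-\theta})$.

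As $\theta$ is a root of maximal length, the extreme eigenvalues of $\ad\theta^\vee$ are $\pm2$, with eigenspaces $\g_{\pm\theta}$. So $b=\exp\theta^\vee$ satisfies (F3) for the pair $(\g_\theta,\g_{-\theta})$. By Remark \ref{analytic}, $X$ is a flag space.

\subsection{Attracting and repelling sets}

Let $Y\neq0$ be an element of $\g$ such that $\ad Y$ is diagonalizable over $\R$. After conjugation, $Y$ lies in the closed positive Weyl chamber. The extreme eigenvalues of $\ad Y$ are then $\pm\ell$, where $\ell=\theta(Y)>0$. Let $W_\pm$ be their eigenspaces and $\pi_\pm$ the spectral projections. For $x\in W_+$ and $x'\in\g$ we have $\kappa(x',x)=\kappa(\pi_-x',x)$. Put
$$F_\pm=\{\xi\in X:\xi\subseteq W_\pm\},$$
and let $L$ be the identity component of the centralizer of $Y$.

\begin{lemma}\label{faces}
The set $F_+$ is the union of the cells $N\g_\beta$ with $\beta\in\mathcal W\theta$ and $\beta(Y)=\ell$. Moreover, $F_\pm=L\g_{\pm\theta}$. For any finite subset of $F_+$, some element of $F_-$ is transverse to all its members.
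\end{lemma}

\begin{proof}
The first statement holds because $N$ preserves $W_+$. Let $\beta$ be as in that statement. Using the reflections in the roots that vanish on $Y$, move $\beta$ to a root $\beta'$ with $(\beta',\alpha)\ge0$ for each simple root $\alpha$ vanishing on $Y$. The same inequality holds for the other simple roots, since otherwise $(s_\alpha\beta')(Y)>\ell$. Hence $\beta'=\theta$. These reflections are represented in $L$, and $N$ acts on $W_+$ through $N\cap L$. So $F_+=L\g_\theta$, and by symmetry $F_-=L\g_{-\theta}$.

Finally, $g\g_\theta$ is transverse to $g\g_{-\theta}$ for every $g\in L$. Since $L$ is connected, analyticity shows that each point of $F_+$ is transverse to a dense open subset of $F_-$.
\end{proof}

\begin{lemma}\label{bridge}
Let $\zeta_\pm\in F_\pm$ be transverse, and let $0\ne y\in\zeta_-$. Then $\pi_+$ and $\pi_-$ map $\xi=\exp(y)\zeta_+$ isomorphically onto $\zeta_+$ and $\zeta_-$, respectively.
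\end{lemma}

\begin{proof}
For $x\in\zeta_+$ we have $\exp(y)x=x+[y,x]+\frac12[y,[y,x]]$, and the three terms have $\ad Y$-eigenvalues $\ell$, $0$ and $-\ell$. So it suffices to show that $(\ad y)^2$ maps $\zeta_+$ isomorphically onto $\zeta_-$. For this we may conjugate the pair to $(\g_\theta,\g_{-\theta})$. Then $y$ lies in an $\mathfrak{sl}_2$-triple with neutral element $\theta^\vee$, whose eigenspaces for $\pm2$ are $\g_{\pm\theta}$. The claim follows from the representation theory of $\mathfrak{sl}_2$.
\end{proof}

The next lemma replaces the choice of a leading vector. It is the only place where (a), (b) and (c) are used.

\begin{lemma}\label{torus}
Let $E\le G$ be a compact abelian subgroup which centralizes $Y$. Then there are $\zeta_\pm\in F_\pm$ such that $\zeta_-$ is transverse to $t\zeta_+$ for every $t\in E$.
\end{lemma}

\begin{proof}
The identity component $T$ of $E$ is a torus, and it acts on the closed manifold $F_+$. In types $C_r$ and $BC_r$ we have $\theta=2e_1$. The cells of $F_+$ are then of the form $N\g_{2e_i}$, of dimension $(i-1)\mu$ by \eqref{cell}.

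In cases (a) and (b), all cells of $F_+$ have even dimension, so its Euler characteristic is positive. By the Lefschetz theorem, a topological generator of $T$ has a fixed point $\zeta_+\in F_+$. The orbit $E\zeta_+$ is finite, and Lemma \ref{faces} provides $\zeta_-$.

In case (c), either $F_+$ is a point and we are done, or $F_+=\{\g_{2e_1}\}\sqcup N\g_{2e_2}$ is a sphere of dimension $\mu\ge2$. In the latter case $\g_{-2e_2}\in F_-$ is transverse to every point of $N\g_{2e_2}$. Indeed, $N$ changes a vector of $\g_{2e_2}$ only by vectors in higher root spaces. Since $L$ is transitive on $F_+$, for each $\zeta\in F_+$ some element of $F_-$ is transverse to all of $F_+\setminus\{\zeta\}$. Now take any $\zeta_+\in F_+$. Its $E$-orbit is a finite union of embedded tori. A sphere of dimension at least $2$ is not a torus, so these have dimension less than $\mu$. Thus we can take $\zeta\notin E\zeta_+$.
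\end{proof}

\begin{lemma}\label{semisimple}
Let $\gamma=t\exp Y$, where $t$ centralizes $Y$ and generates a relatively compact subgroup of $G$. Then:
\begin{enumerate}
\item some $\xi\in X$ is transverse to $\gamma\xi$;
\item some $\xi\in X$ detects both $\gamma$ and $\gamma^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\zeta_+\in F_+$. By Lemma \ref{faces}, there is $\zeta_-\in F_-$ transverse to both $\zeta_+$ and $\gamma\zeta_+$. Let $0\ne y'\in\zeta_-$. The eigenvalues of $\gamma$ on $W_-$ have modulus $e^{-\ell}\neq 1$, so $y'=\gamma y-y$ for some $y\in W_-$. Put $\xi=\exp(y)\zeta_+$. Since $W_-$ is abelian, $\exp(-y)$ carries the pair $(\xi,\gamma\xi)$ to $(\zeta_+,\exp(y')\gamma\zeta_+)$. By Lemma \ref{bridge}, $\pi_-$ maps $\exp(y')\gamma\zeta_+$ isomorphically onto $\zeta_-$, which is transverse to $\zeta_+$. So the pair is transverse.

(2) Let $E$ be the closure of $\langle t\rangle$. Take $\zeta_\pm$ from Lemma \ref{torus}, and then $\xi$ from Lemma \ref{bridge}. Let $x_1,\dots,x_d$ be a basis of $\xi$, and put $v=x_1\wedge\dots\wedge x_d$. On $\g$ we have $e^{-m\ell}\gamma^m=t^m\pi_++o(1)$ as $m\to+\infty$. Hence
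$$e^{-m\ell d}B(v,\gamma^mv)=\det\bigl(\kappa(\pi_-x_i,\,t^m\pi_+x_j)\bigr)_{i,j}+o(1).$$
The vectors $\pi_\pm x_i$ form bases of $\zeta_\pm$. By the choice of $\zeta_\pm$ and the compactness of $E$, the determinant is bounded away from zero. The norms of $\gamma^m$ and $\gamma^{-m}$ on $V$ are $O(e^{m\ell d})$, and $B(v,\gamma^{-m}v)=B(v,\gamma^mv)$. So $\xi$ detects $\gamma$ and $\gamma^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocompact}]
Let $\Gamma$ be a torsion-free cocompact lattice, and let $1\ne\gamma\in\Gamma$. By cocompactness the conjugacy class of $\gamma$ in $G$ is closed, so $\gamma$ is semisimple. Write $\gamma=t\exp Y$ with commuting elliptic and hyperbolic parts. Then $Y\ne0$, since $\langle\gamma\rangle$ is infinite and discrete.

By Lemma \ref{semisimple}(1), applied to the non-trivial powers of $\gamma$, none of these powers is scalar on $V$ and the first condition of Lemma \ref{criterion} holds. The second condition is Lemma \ref{semisimple}(2). So every element of $\Gamma$ has a uniformly wandering set, and Theorem \ref{pingpong} applies. The subgroup it provides is free, because $\Gamma$ is torsion-free and has no non-trivial scalars.
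\end{proof}

\end{document}
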